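\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Analytic Birkhoff conjecture]{Analytic Birkhoff conjecture for billiards on surfaces of constant curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\gamma$ be a real-analytic closed convex curve of positive curvature on the Sphere, the Hyperbolic plane or the Euclidean plane. We prove that if the billiard inside $\gamma$ has a non-constant analytic or meromorphic first integral, or a smooth Morse--Bott one, then $\gamma$ is an ellipse. An analytic integral near a single heteroclinic cycle already suffices. The same holds for Outer billiards. The main tool is a theorem valid for every analytic table: any finite piece of a trajectory is a rational function of the rest of the trajectory and its derivatives.
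\end{abstract}

\maketitle

\section{Motivation and the results}

Birkhoff's conjecture says that ellipses are the only convex tables with integrable billiard dynamics. It makes sense on each simply connected surface $\Sigma$ of constant curvature $K=0,\pm1$. We prove it for analytic tables when integrability has its classical meaning, the existence of an analytic first integral on the phase space.

An \emph{oval} is a simple closed real-analytic curve $\gamma\subset\Sigma$ of positive geodesic curvature. The billiard map $T$ acts on the open cylinder $\A$ of oriented geodesics crossing $\gamma$ transversally. We also consider the Outer billiard around a plane oval; then $\A$ is the exterior of the oval.

\begin{example}
Realize $\Sigma$ in $\R^3$ by the equation $K(r_1^2+r_2^2)+r_3^2=1$. An \emph{ellipse} is an oval cut out by a quadratic cone. Its billiard has an integral quadratic in velocities. Unless the ellipse is a circle, the major axis is a hyperbolic periodic orbit, and the trajectories through the foci form its separatrices.
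\end{example}

The case of integrals polynomial in velocities, the Algebraic Birkhoff conjecture, was first studied by Bolotin \cite{Bo}. It was settled by Bialy and Mironov \cite{BM1,BM2} together with Glutsyuk \cite{G1}, and for Outer billiards by Tabachnikov \cite{T} and Glutsyuk and Shustin \cite{GS}. These proofs start from the fact that a polynomial integral makes the boundary algebraic. An analytic integral gives no such information at the outset.

In the Euclidean plane much more is known, including the local theorem of Kaloshin and Sorrentino \cite{KS} and the centrally symmetric case \cite{BM3}. Recent preprints of OpenAI \cite{O} prove that a smooth plane table is an ellipse if a neighborhood of the boundary is foliated by invariant curves. These results concern $K=0$. A rigidity theorem available for all four billiards, which we shall use, is the following.

\begin{theorem}[Bialy \cite{Bi1,Bi2,Bi3}]\label{hopf}
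Suppose that all of $\A$ is foliated by continuous non-contractible invariant curves. Then the oval is a circle or, in the case of Outer billiard, an ellipse.
\end{theorem}

Our main result is:

\begin{theorem}\label{main}
Let $T$ be the billiard map of an oval on the Sphere, the Hyperbolic plane or the Euclidean plane, or the Outer billiard map of a plane oval. Suppose that $T$ has on $\A$ a non-constant real-analytic or meromorphic first integral, or a $C^\infty$ Morse--Bott first integral. Then the oval is an ellipse.
\end{theorem}

Nothing is assumed about the integral at the ends of $\A$. In fact only a small part of $\A$ matters. Let $S=T^q$. A \emph{cycle} consists of distinct fixed points $O_1,\dots,O_r$ of $S$ and the $S$-orbits of non-fixed points $z_1,\dots,z_r$ such that
$$
S^{-k}z_i\to O_i,\qquad S^kz_i\to O_{i+1}\qquad(k\to+\infty,\ O_{r+1}=O_1).
$$
If $r=1$ we require $O_1$ to be hyperbolic. An \emph{integral near the cycle} is a nowhere locally constant function $F$ with $F\circ S=F$ in a neighborhood of this compact set.

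\begin{theorem}\label{local}
Suppose that $T$ has a meromorphic integral near some cycle. Then the oval is an ellipse. The same is true for a $C^\infty$ integral, provided that each $O_i$ is hyperbolic and $F-F(O_i)$ is not flat at $O_i$.
\end{theorem}

To our knowledge, Theorem \ref{local} is new also in the Euclidean plane, since it assumes nothing near the boundary. For symmetric entire perturbations of an ellipse, non-integrability near the separatrices was proved by Delshams and Ram\'irez-Ros \cite{DR}.

\begin{remark}
Suppose that the boundary is only $C^\infty$, with positive curvature, but the integral is analytic near all geodesics meeting the closed table. The integral is constant on the tangent geodesics. So the dual curve is a $C^\infty$ curve contained in an analytic curve, and is therefore analytic. Thus Theorem \ref{main} applies. In particular, it gives a new proof of the Algebraic Birkhoff conjecture for such tables.
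\end{remark}

The proof has three parts. We use the coordinates $x=r_1/r_3$, $y=r_2/r_3$, placing a spherical oval in the hemisphere $r_3>0$. Geodesics become straight lines $y=ax+b$. For Outer billiard, $\gamma$ will denote the polar dual of the oval with respect to an interior origin, so that points of $\A$ again become chords of $\gamma$.

For a point of $\A$, let $\ell_j=(a_j,b_j)$, $j\in\Z$, be the lines of its trajectory and $p_j=(x_j,y_j)=\ell_{j-1}\cap\ell_j$ the impact points. All of them are meromorphic functions on $\A$. Given a collection of such variable lines, we write $\langle\cdots\rangle$ for the field generated over $\C$ by their coordinates and by all partial derivatives with respect to the coordinates of one of the lines. By the chain rule, it does not matter which one. Put
$$
\cL=\langle\ell_j:\ j\in\Z\rangle,\qquad
\cL_{m,n}=\langle\ell_j:\ j\le m\ \text{or}\ j\ge n\rangle .
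$$
The first theorem does not assume integrability.

\begin{theorem}\label{rational}
For every oval and all $m<n$ one has $\cL_{m,n}=\cL$.
\end{theorem}

The idea that intermediate lines depend \emph{algebraically} on the jets of the end lines comes from \cite{O}, where it is used in the plane to control monodromy. Our Lemma \ref{ends} follows the scheme outlined in the introduction of that work: a finite system for jets, then a scaling at coalescing impacts. We give a complete proof and use no result of \cite{O}.

A heteroclinic trajectory spends all but finitely many steps near periodic orbits, where it is easily continued to complex time. Theorem \ref{rational} continues the remaining steps, and this gives:

\begin{theorem}\label{cycle}
If $T$ has a meromorphic integral near a cycle, then $\gamma$ lies on a rational algebraic curve and the field $\C(p_j:\ j\in\Z)$ is finitely generated.
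\end{theorem}

The last part is algebraic. As in \cite{GS,G1}, it studies the quasi-homogeneous models of the local branches of the complex curve.

\begin{theorem}\label{algebra}
If $\gamma$ lies on a rational algebraic curve and the field $\C(p_j:\ j\in\Z)$ is finitely generated, then $\gamma$ is a conic.
\end{theorem}

We first deduce Theorems \ref{local} and \ref{main} from these statements. By Moser's theorem \cite{M}, near a hyperbolic fixed point with positive multipliers there are analytic symplectic coordinates in which
\begin{equation}\label{moser}
S(\xi,\eta)=(e^{\lambda(J)}\xi,\ e^{-\lambda(J)}\eta),\qquad J=\xi\eta,\quad\lambda(0)>0 .
\end{equation}
The expansion of a smooth or meromorphic integral along either axis is a formal series in $J$ alone. Indeed, its leading term $G(\xi)\eta^k$ satisfies $G(e^{\lambda(0)}\xi)=e^{k\lambda(0)}G(\xi)$, so $G=c\xi^k$; we subtract $cJ^k$ and repeat. In particular, a meromorphic integral is a function of $J$.

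\begin{proof}[Proof of Theorem \ref{local}]
The meromorphic case follows from Theorems \ref{cycle} and \ref{algebra}. In the smooth case, we may double $q$ so that (\ref{moser}) applies. Transport the local integrals $J_i$ and $J_{i+1}$ to $z_i$ by powers of $S$. The Taylor series of $F$ at $z_i$ is a non-constant formal function of each of them. Hence the analytic form $dJ_i\wedge dJ_{i+1}$ vanishes, and $J_{i+1}=h_i(J_i)$ for an analytic diffeomorphism germ $h_i$. The real germ $h=h_r\circ\dots\circ h_1$ preserves a non-constant formal series, so $h\circ h=\mathrm{id}$. Therefore $J_1\cdot h(J_1)$ extends to an analytic integral near the cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use standard facts of Aubry--Mather theory \cite{Ba}. Fix a rational rotation number, with denominator $q\ge2$. The minimal periodic orbits are the absolute minima of an analytic action function of the boundary points $s_0,\dots,s_{q-1}$. They have no conjugate points, so the Hessian in $s_1,\dots,s_{q-1}$ is non-degenerate. Eliminating these variables, we see that the closed set of initial points $s_0$ of these orbits is locally the zero set of an analytic function. Hence it is finite or the whole circle.

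Suppose that it is the whole circle for every rational rotation number. We get invariant graphs ordered by rotation number. At any rotation number, their limits from above and from below coincide, because minimal orbits with the same rotation number then do not cross. These graphs fill $\A$. Indeed, an orbit beyond all of them would approach an end of $\A$ with summable grazing angles (at the infinite end of Outer billiard, with summable inverse distances). This is impossible, since these quantities satisfy $\tau_{j+1}=\tau_j+O(\tau_j^2)$. So Theorem \ref{hopf} applies.

Otherwise some rotation number has finitely many minimal periodic points, and at least two. Neighboring ones are joined by minimal heteroclinic orbits, so there is a cycle. If $F$ is meromorphic, Theorem \ref{local} finishes the proof.

Let $F$ be Morse--Bott. Each $O_i$ is the limit of a non-periodic orbit in its own level set, so it is not an isolated extremum. If it were regular or lay on a critical curve, then locally $F-F(O_i)=I$ or $\pm I^2$ with $dI\ne0$. The map $S^2$ would commute with the Hamiltonian flow of $I$, and so would fix the curve $I=0$ pointwise, which is impossible. Thus $O_i$ is a Morse saddle of $F$. On the separatrix containing the orbit, a power of $S$ is a non-zero time shift along a vector field with a simple zero. Hence $O_i$ is hyperbolic, and Theorem \ref{local} applies again.
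\end{proof}

Theorems \ref{rational}, \ref{cycle} and \ref{algebra} are proved in Sections \ref{sec:rational}, \ref{sec:cycle} and \ref{sec:algebra} respectively.

\section{Proof of Theorem \ref{rational}}\label{sec:rational}

\subsection{The reflection law}
The metric defines a quadratic form $Q$ on the coefficients of the equation of a line. In our chart $Q(a,b)=1+a^2+Kb^2$. Lines with $Q=0$ are called \emph{isotropic}. Reflection in a non-isotropic line $\ell^*$ is induced by the linear map
$$
\ell\mapsto\ell-2\,\frac{Q(\ell,\ell^*)}{Q(\ell^*)}\,\ell^*,
$$
which preserves $Q$. Outer billiard obeys the same rule with $Q=b^2$.

Let $y=f(x)$ be a mirror with tangent line $\ell^*=(f',f-xf')$. The slopes $a_\pm$ of a line and of its reflection at $(x,f(x))$ satisfy
\begin{equation}\label{law}
\frac1{a_+-f'}+\frac1{a_--f'}=-\frac{Q_a-xQ_b}{Q}(\ell^*).
\end{equation}
Reflection preserves the area form
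$$
\omega=Q^{-3/2}\,da\wedge db .
$$
If the mirror depends on a parameter $\varepsilon$, then the variation of the reflected line is Hamiltonian. By the first variation of length, the Hamiltonian is twice the normal velocity of the mirror times the sine of the angle between the line and the mirror. Up to sign, it equals
\begin{equation}\label{ham}
w\,\partial_\varepsilon f(x,\varepsilon),\qquad w=\frac{2(a-f')}{Q(\ell^*)\sqrt{Q(\ell)}},
\end{equation}
where $\ell=(a,b)$ is the incoming line. These statements are algebraic identities in the jets of $f$ and the coefficients of $Q$. They hold for all positive definite $Q$, that is, for the Sphere in an arbitrary affine chart. Hence they hold for every complex $Q$ and for holomorphic or formal mirrors.

Suppose that $f''\ne0$ and $Q(\ell^*)\neq0$. Let the tangent of slope $a$ touch the mirror at $x^*(a)$ and have intercept $b^*(a)$. Write a nearby line as $b=b^*(a)+\tau^2$, and call $\tau^2$ its \emph{gap}. The line meets the mirror at $x=x^*(a)\pm\sqrt{2/f''}\,\tau+O(\tau^2)$. By (\ref{law}), reflection at the point with the plus sign is holomorphic in $(a,\tau)$ and has the form
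\begin{equation}\label{graze}
(a,\tau)\mapsto\bigl(a+C(a)\tau+O(\tau^2),\ \tau+O(\tau^2)\bigr),\qquad C=2\sqrt{2f''}.
\end{equation}
For the oval itself and $\tau>0$, this is the map $T$.

Thus the elements of $\cL$ are meromorphic in $(a,\tau)$ near $\tau=0$. Any finitely many elements of the algebraic closure $\overline\cL$ can be realized as meromorphic functions of $(a,\tau^{1/k})$ near a generic point $(a_*,0)$.

A \emph{line over} $\overline\cL$ is a pair $(a,b)$ of its elements with $da\wedge db\ne0$. Two distinct lines are \emph{adjacent} if their intersection point $(x,y)$ satisfies $dx\ne0$, $dy=f'dx$ for some $f'$, and (\ref{law}) holds with $Q(\ell^*)\ne0$. In other words, the point moves along a mirror that reflects one line into the other. Isomorphisms of differential fields preserve adjacency. We shall often use that derivations extend uniquely to algebraic extensions, and so commute with Galois automorphisms.

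\begin{lemma}\label{neighbor}
Let $m\neq\ell_{j\pm1}$ be a line over $\overline\cL$ adjacent to $\ell_j$. Then near a generic point $(a_*,0)$ we have $m=R(\ell_j)$, where $R$ is the reflection in a holomorphic mirror transversal to $\ell_j$. In particular, $R$ is a local biholomorphism of the space of lines. The impact point on this mirror is non-constant along $\tau=0$.
\end{lemma}

\begin{proof}
The map $p=m\cap\ell_j$ into $\C P^2$ has rank one and is holomorphic at a generic point of $\tau=0$. The point $p(a,0)$ lies on the tangent to $\gamma$ of slope $a$, so it is not constant. By the rank theorem, near a generic $a_*$ the image of $p$ is a smooth curve with non-isotropic tangent. If this curve were tangent to $\ell_j(a,0)$ at $p(a,0)$ for all $a$, it would be the envelope $\gamma$. Then $p=p_j$ or $p_{j+1}$, and $m=\ell_{j\mp1}$.
\end{proof}

\subsection{Algebraic dependence on the ends}

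\begin{lemma}\label{ends}
Let $m=\ell_n$, or let $m\ne\ell_{n\pm1}$ be a line over $\overline\cL$ adjacent to $\ell_n$. Then $\ell_1,\dots,\ell_n$ are algebraic over $\langle\ell_0,m\rangle$.
\end{lemma}

\begin{proof}
The chain from $\ell_0$ to $m$ has $M=n$ or $M=n+1$ reflections, and we may assume $M\ge2$. In this proof $x_1,\dots,x_M$ are the abscissas of its impact points and $w_1,\dots,w_M$ are the weights (\ref{ham}). In the coordinates $(a,\tau)$ of $\ell_n$, formula (\ref{graze}) gives
$$
x_i=x^*(a)-\bigl(2(n-i)+1\bigr)\sqrt{2/f''}\,\tau+O(\tau^2),\qquad i\le n .
$$
If $M=n+1$, then $x_M$ is even in $\tau$ by Lemma \ref{neighbor}. Hence on a small bidisc around a generic point $(a_*,0)$ the forms $dx_i$ are pairwise independent, each $x_i$ is univalent in $a$, and $w_i\ne0$ for $\tau\ne0$.

\smallskip
\emph{Step 1: a formal deformation.} Suppose that a coordinate $v$ of some $\ell_i$ is transcendental over $\langle\ell_0,m\rangle$. Then $\langle\ell_0,\dots,\ell_n,m\rangle$ has a derivation $D$ that vanishes on $\langle\ell_0,m\rangle$ and satisfies $Dv=1$.

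Take the smallest $\C$-algebra that contains the coordinates of the lines and impact points and the slopes of the mirrors, and is closed under $D$ and under the partial derivatives $\partial$ with respect to $(a_0,b_0)$. It is countably generated. So all its elements are holomorphic at some point $z$ with $\tau=\tau_0\ne0$, which may be taken arbitrarily close to $(a_*,0)$. The map
$$
g\longmapsto\sum_{k,\alpha}\frac{(D^k\partial^\alpha g)(z)}{k!\,\alpha!}\,\varepsilon^k\,(\ell_0-\ell_0(z))^\alpha
$$
is a ring homomorphism commuting with $\partial$. It therefore turns our chain into a formal chain of adjacent lines $\ell_i^\varepsilon$ whose ends $\ell_0$, $m$ do not depend on $\varepsilon$. Its mirrors are formal curves
$$
y=f_i(x,\varepsilon)=f_i(x)+\sum_{k\ge1}\varepsilon^k\nu_{ik}(x).
$$
Since $Dv=1$, not all of $\nu_{11},\dots,\nu_{n1}$ vanish.

\smallskip
\emph{Step 2: the coefficients are holomorphic.} The composition of the $M$ reflections is independent of $\varepsilon$. So the sum of their Hamiltonians (\ref{ham}) is a function of $\varepsilon$ only. Its coefficient of $\varepsilon^{k-1}$ gives
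\begin{equation}\label{abel}
\sum_{i=1}^Mw_i\,\nu_{ik}(x_i)=B_k .
\end{equation}
Here $B_k$ is a polynomial in the $\nu_{ij}^{(s)}(x_i)$ with $j<k$, whose coefficients are holomorphic in the bidisc for $\tau\ne0$.

We apply Abel's method from web geometry. Take the $M$ partial derivatives of (\ref{abel}) of order $M-1$. The coefficients of the unknowns $\nu_{ik}^{(M-1)}(x_i)$ form a matrix with columns $w_i(dx_i)^{M-1}$. It is invertible, because the $dx_i$ are pairwise independent. Hence on the disc $\tau=\tau_0$ the vector $\bigl(\nu_{ik}^{(s)}(x_i)\bigr)_{i\le M,\,s\le M-2}$ satisfies a linear inhomogeneous ordinary differential equation. By induction on $k$, its coefficients are holomorphic on the whole disc. So $\nu_{ik}$ converges and extends to the image of this disc under $x_i$. Since $z$ is close to $(a_*,0)$, all the $\nu_{ik}(x_i)$ are holomorphic on a smaller bidisc around $(a_*,0)$ containing $z$.

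\smallskip
\emph{Step 3: the grazing limit.} Truncate the series $f_i(x,\varepsilon)$ after $\varepsilon^n$. We obtain holomorphic mirrors for which the composition of the reflections is constant modulo $\varepsilon^{n+1}$ for $\tau\neq0$. Now let $(a,\tau)$ be the coordinates of $\ell_0$, and put
$$
\varepsilon=\tau^2\delta,\qquad c_i=\nu_{i1}(x^*(a)),\quad i\le n .
$$
The tangent of slope $a$ to the $i$-th mirror has intercept $b^*(a)+\varepsilon c_i+O(\varepsilon^2)$. By (\ref{graze}) and induction on $i$, the line $\ell_{i-1}^\varepsilon$ is holomorphic in $(a,\tau,\delta)$. Its gap is $\tau^2+O(\tau^3)$ with respect to $\gamma$, and $\tau^2(1-c_i\delta)+O(\tau^3)$ with respect to the $i$-th mirror. Hence the slope of $\ell_n^\varepsilon$ is
$$
a+C(a)\,\tau\sum_{i=1}^n\sqrt{1-c_i\delta}+O(\tau^2).
$$
On the other hand, modulo $\delta^{n+1}$ the line $\ell_n^\varepsilon$ is either $\ell_n$, or the reflection of $m$ in a transversal mirror displaced by $O(\tau^2)$. In both cases its slope is $a+nC(a)\tau+O(\tau^2)$. Therefore
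$$
\sum_{i=1}^n\sqrt{1-c_i\delta}\equiv n\pmod{\delta^{n+1}} .
$$
This means that $\sum_ic_i^k=0$ for $k=1,\dots,n$. So all $c_i$ vanish identically, contrary to Step 1.
\end{proof}

\subsection{Quadrilaterals}
Say that a mirror $y=f(x)$ is \emph{of type} $\gamma$ if $f$ satisfies exactly the same algebraic differential equations over $\C(x)$ as the oval. The next lemma is a statement about complex billiards with a two-parameter family of quadrilateral orbits; compare \cite{G2}.

\begin{lemma}\label{quad}
Let $k\ne k'$ be lines over $\overline\cL$. There is at most one line adjacent to both of them through mirrors of type $\gamma$.
\end{lemma}

\begin{proof}
Let $m$ be such a line. The points $A=k\cap m$ and $B=m\cap k'$ are distinct, since otherwise $k=k'$. They determine $m$, so $x_A,x_B$ are independent variables. Functions of $x_A$ and functions of $x_B$ are linearly disjoint over $\C$. Hence $\langle k,m,k'\rangle$ is the field of fractions of the tensor product of two copies of $\C(x,f,f',\dots)$, where $f$ describes $\gamma$. The same is true of $\langle\ell_0,\ell_1,\ell_2\rangle$. So there is an isomorphism of differential fields taking $(k,m,k')$ to $(\ell_0,\ell_1,\ell_2)$. By Lemma \ref{ends}, $m$ is algebraic over $\langle k,k'\rangle$.

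Suppose that there is a second such line. It is also algebraic over $\langle k,k'\rangle$. Extending the isomorphism to algebraic closures, we get a line $m'\ne\ell_1$ over $\overline\cL$ adjacent to $\ell_0$ and to $\ell_2$. Apply Lemma \ref{neighbor} to both pairs. It follows that for some $i\in\{-1,0\}$ and $j\in\{2,3\}$ the line $\ell_j$ is a holomorphic function of $(a_i,b_i)$ near a tangent to $\gamma$. But by (\ref{graze}), $a_j=a_i+(j-i)C\tau+O(\tau^2)$ is not even in $\tau$.
\end{proof}

\subsection{End of the proof}
By Lemma \ref{ends}, $\cL$ is a finite extension of every $\cL_{m,n}$. Put
$$
e(n)=[\cL_{0,n}(\ell_1):\cL_{0,n}]=[\cL_{1,n}:\cL_{0,n}] .
$$
This sequence is non-decreasing. Composition with $T$ shifts all indices, so
$$
P(n):=[\cL:\cL_{0,n}]=e(1)\cdots e(n).
$$
Suppose that the theorem fails, and take the least $n$ with $P(n)>1$. Then $\ell_{n-1}\notin\cL_{0,n}$, so an automorphism $\sigma$ of $\overline\cL$ over $\cL_{0,n}$ moves $\ell_{n-1}$. The line $m=\sigma\ell_{n-1}$ is adjacent to $\ell_n$ and differs from $\ell_{n-1}$ and from $\ell_{n+1}=\sigma\ell_{n+1}$. By Lemma \ref{ends}, $\ell_n$ is algebraic over $\langle\ell_0,m\rangle$. Applying $\sigma^{-1}$ and shifting indices, we find that $\ell_1$ is algebraic over $\langle\ell_{1-n},\ell_0\rangle$. This field lies in every $\cL_{0,k}$, so the sequence $e(k)$ is bounded.

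Thus $e(n)=e\ge2$ and $P(n)=c\,e^n$ for all large $n$. The following count is modeled on the theory of automorphisms of totally disconnected groups \cite{W}. Take $n$ large and put $\mathcal K=\cL_{-n,n}$. The lines $\ell_{1-n},\dots,\ell_{-1}$ generate an extension of degree $P(n)$ over $\cL_{-n,0}$, hence of degree at least $P(n)$ over its subfield $\mathcal K(\ell_0)$. The tower $\mathcal K\subset\mathcal K(\ell_0)\subset\cL_{0,n}\subset\cL$ then gives
\begin{equation}\label{bound}
[\mathcal K(\ell_0):\mathcal K]\le\frac{P(2n)}{P(n)^2}=\frac1c .
\end{equation}

Let $\mathcal N_j$ be the normal closure of $\mathcal K(\ell_j)$ over $\mathcal K$. If $\mathcal N_j\subset\mathcal N_{j+1}$ for all $-n<j<0$, then $\mathcal N_0$ contains $\cL_{0,n}$, which has degree $e^n$ over $\mathcal K$. For large $n$ this contradicts (\ref{bound}). So $\ell_j\notin\mathcal N_{j+1}$ for some such $j$. Choose an automorphism $g$ of $\overline\cL$ over $\mathcal N_{j+1}$ with $g\ell_j\ne\ell_j$. Since $e(n-j)\ge2$, there is also an automorphism $h$ over $\mathcal K(\ell_j)$ with $h\ell_{j+1}\ne\ell_{j+1}$.

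Both $\ell_{j+1}$ and $h\ell_{j+1}$ are adjacent to $\ell_j$. They are fixed by $g$, so both are also adjacent to $g\ell_j$. All four mirrors are Galois conjugates of $\gamma$, and so are of type $\gamma$. This contradicts Lemma \ref{quad} and proves Theorem \ref{rational}.

\section{Proof of Theorem \ref{cycle}}\label{sec:cycle}

We replace $S$ by a power whenever convenient.

\subsection{One heteroclinic orbit}
Let $z$ be one of the points $z_i$, with limits $O_-$ and $O_+$. Indeterminacy points of $F$ are isolated, while the orbit of $z$ accumulates at $O_-$. So $F$ has a value at $z$, and after a M\"obius transformation this value is $0$.

The curve $F=0$ has finitely many real half-branches at $O_-$. We may assume that the far backward orbit of $z$ lies on one of them, invariant under $S$. Along it $F=\pm I^\mu$ with $dI\ne0$, and we may assume $I\circ S=I$. Then $S$ commutes with the Hamiltonian flow of $I$, so it is the shift by a time depending only on $I$. This time is not zero at $I=0$. Replacing $I$ by a function of $I$, we make it equal to $1$.

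Let $\theta$ be the time of this flow. We obtain a real-analytic local diffeomorphism $W$ from a neighborhood of $\R\times\{0\}$ into $\A$ such that
\begin{equation}\label{shift}
W(\theta+1,I)=S\,W(\theta,I),\qquad W(0,0)=z .
\end{equation}
It is given by the flow for $\theta\ll0$ and is extended by (\ref{shift}). The same construction at $O_+$, started from the same coordinates $(\theta,I)$ near $z$, gives a map that agrees with $W$ near $(0,0)$, and hence everywhere. Its time shift is again $1$, because $W(\cdot,0)$ is not periodic. So for $\theta\gg0$ the map $W$ is given by the flow along a half-branch at $O_+$.

Let $\zeta$ be a uniformizing parameter on the complex branch at $O_-$ containing our half-branch. The vector field continues holomorphically, possibly with several values, to a neighborhood of the punctured branch. On the branch it has the form
$$
\frac{d\zeta}{d\theta}=\zeta^\kappa u(\zeta),\qquad u(0)\ne0,\quad\kappa\in\mathbb Q .
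$$
Here $\kappa\ge1$, since the time needed to reach $O_-$ is infinite. If $\kappa=1$, we may choose $\zeta$ so that $\zeta=e^{\lambda\theta}$ with $\lambda>0$. If $\kappa>1$, the derivative of $\zeta^{1-\kappa}$ in $\theta$ is close to a non-zero constant $c$. Then the solution continues along vertical lines far to the left and along large half-circles, with $\zeta^{1-\kappa}\sim c\,\theta$.

In both cases $W$ extends holomorphically to a neighborhood of $\{\operatorname{Re}\theta<-R_0\}\times\{0\}$ in $\C^2$, with values near $O_-$. Likewise it extends near $\{\operatorname{Re}\theta>R_0\}\times\{0\}$, with values near $O_+$.

Fix any strip $\Pi=\{|\operatorname{Re}\theta|\le R\}$. By (\ref{shift}) there is $n$ such that every $\ell_j\circ W$ with $|j|\ge n$ is meromorphic near $\Pi\times\{0\}$. By Theorem \ref{rational}, $\cL=\cL_{-n,n}$. Hence \emph{every $p_j\circ W$ extends meromorphically to a neighborhood of $\Pi\times\{0\}$.} In particular, $p_j(W(\theta,0))$ is meromorphic on all of $\C$.

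Suppose that $\kappa>1$. Continuing along large half-circles, we get $p_j(W(\theta,0))\to p_j(O_-)$ as $\theta\to+\infty$, for all $j$. So $O_+=O_-$, and by the definition of a cycle this point is hyperbolic. But $S$ is tangent to the identity on the branch, a contradiction.

Thus $\kappa=1$, and the same holds at $O_+$. So all points $O_i$ are hyperbolic. The function $p_j(W(\theta,0))$ has period $2\pi i/\lambda$ and finite limits as $\operatorname{Re}\theta\to\pm\infty$, so it is a rational function of $e^{\lambda\theta}$. It is non-constant for $j=0$ or $j=1$. Therefore $\gamma$ lies on a rational curve.

\subsection{Nearby level curves}
Take the coordinates (\ref{moser}) at each $O_i$. There $F$ is a function of $J$. For both the incoming and the outgoing orbit, the flow used above is that of $\lambda(J)(\xi\partial_\xi-\eta\partial_\eta)$. Along each heteroclinic orbit, $I$ and the functions $J$ at the two ends are related by real-analytic diffeomorphisms. The resulting return map of $I$ around the cycle preserves $F$, so its square is the identity.

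Take $R$ so large that the edges of the strips $\Pi$ are mapped into these charts. The functions $p_j\circ W$, $0\le j<q$, are meromorphic near $\Pi'\times\{0\}$ for any compact rectangle $\Pi'\subset\Pi$. They are invariant under $\theta\mapsto\theta+2\pi i/\lambda(J)$, because this is so near the left edge. Hence for each small real $I\ne0$ they are meromorphic in $\theta$ on the whole strip $\Pi$, with a common imaginary period.

Beyond the right edge of $\Pi$, they continue along the complex flow line in the annulus $\xi\eta=J$ at $O_+$, until this line reaches the strip of the next heteroclinic orbit. The two time coordinates differ by a translation. Proceeding in this way in both directions, we extend the functions meromorphically to $\C$. After two turns around the cycle we return to the same value of $I$. This gives a second common period, with non-zero real part.

So for each small real $I\ne0$ the functions
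$$
E_j(\theta)=p_j(W(\theta,I)),\qquad0\le j<q,
$$
are \emph{elliptic}, with a common lattice. By (\ref{shift}), $W(\cdot,I)$ extends analytically to the whole real axis. Hence
$$
p_{j+qk}(W(\theta,I))=E_j(\theta+k)\qquad\text{for all }k\in\Z .
$$

The ring $\mathbb Q[x_j,y_j:\ j\in\Z]$ of analytic functions on $\A$ is countable. Choose a real point $W(\theta,I)$, with small $I\ne0$, at which none of its non-zero elements vanishes. The elliptic curve, its points $\theta$ and $1$, and the maps $E_j$ are defined over a finitely generated subfield of $\C$. By the addition theorem, this subfield contains all the values $E_j(\theta+k)$. So evaluation embeds $\mathbb Q(x_j,y_j:\ j\in\Z)$ in a finitely generated field. A subfield of a finitely generated field is finitely generated, and Theorem \ref{cycle} follows.

\section{Proof of Theorem \ref{algebra}}\label{sec:algebra}

Let $\tilde\gamma\cong\C P^1$ be the normalization of the complex curve containing $\gamma$, and let $d$ be the degree of that curve. By assumption, $\C(p_j:\ j\in\Z)$ is a finite extension of $\C(p_0,p_1)=\C(\tilde\gamma\times\tilde\gamma)$.

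At a point of $\tilde\gamma$, choose a complex affine chart and a local parameter $t$ such that
$$
x=t^\alpha,\qquad y=t^\beta(1+O(t)),\qquad1\le\alpha<\beta .
$$
Give the line coordinates $a$ and $b$ the weights $\beta-\alpha$ and $\beta$. In this chart $Q(a,b)$ is a polynomial of degree at most two. Let $Q_0$ be its part of lowest weight $\rho$, and put
$$
N=2\beta-\alpha-\tfrac32\rho .
$$
This is the weight of $\omega$. We call the point \emph{exceptional} if $\beta=2\alpha=\rho$. Comparing the weights of $1,a,b,a^2,ab,b^2$, we see that at all other points $Q_0$ is a monomial and $N\ne0$.

\subsection{Local branches}

\begin{lemma}\label{branch}
At every non-exceptional point, $(\alpha,\beta)=(1,2)$.
\end{lemma}

\begin{proof}
By (\ref{graze}), the germ of $T$ continues along the diagonal of $\tilde\gamma\times\tilde\gamma$ outside a finite set. Continuation preserves algebraic relations. Let $t_j$ be the parameters of the impact points near our point, and put $\psi=t_1/t_0$.

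Divide $x$ by $t_0^\alpha$ and $y$ by $t_0^\beta$. The rescaled curve and form depend holomorphically on $t_0$. At $t_0=0$ they become the \emph{model}: the curve $(t^\alpha,t^\beta)$ with the form $Q_0$, whose tangents at $t\ne0$ are not isotropic. Hence $t_{j+1}/t_j$ is holomorphic in $(t_0,\psi)$ near $(0,1)$. Its value at $t_0=0$ is $\Phi^j(\psi)$, where $\Phi:t_1/t_0\mapsto t_2/t_1$ is the billiard germ of the model. This germ has real coefficients, and $\Phi'(1)=1$.

The valuation $\operatorname{ord}_{t_0}$ on $\C(p_0,p_1)$ has residue field $\C(\psi)$. A finite extension of fields induces a finite extension of residue fields. Therefore
$$
\mathcal E=\C(\Phi^j(\psi):\ j\in\Z)
$$
is the function field of a compact curve. From now on we work only with the model. The projective map $(x,y)\mapsto(x/y,1/y)$, together with $t\mapsto1/t$, replaces $(\alpha,\beta,N)$ by $(\beta-\alpha,\beta,-N)$ and $Q_0$ by another monomial. So we may assume $N>0$. Up to a constant factor, the possible forms are:
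$$
\begin{array}{c|cccc}
Q_0&1&a&b&a^2\\ \hline
N&2\beta-\alpha&(\alpha+\beta)/2&\beta/2-\alpha&2\alpha-\beta
\end{array}
$$

The area form of the model is $t_0^{N-1}\varpi(\psi)\,d\psi\wedge dt_0$, where $\varpi^2$ is rational and $\varpi$ has a simple zero at $1$. Its invariance means that
\begin{equation}\label{area}
\psi^N\varpi(\Phi(\psi))\,\Phi'(\psi)=\varpi(\psi).
\end{equation}
This gives $\Phi(1+s)=1+s-\frac N3s^2+O(s^3)$. So $\Phi$ induces a non-trivial automorphism of the curve of $\mathcal E$ that is tangent to the identity at a point. Such a curve is $\C P^1$, and the automorphism is $u\mapsto u+1$ in a suitable coordinate. Normalize $u$ to have zero constant term in $s$. Then $\psi$ is a real rational function of $u$, and
$$
\psi(u)=1+\frac3{Nu}+O(u^{-2}).
$$

Put $H(u)=\bigl(\varpi(\psi(u))\psi'(u)\bigr)^2$. By (\ref{area}), $\psi^{2N}=H(u)/H(u+1)$. So the orders of $\psi$ add up to zero along each coset $u+\Z$. Hence
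$$
\psi(u)=X(u+1)/X(u)
$$
for a unique monic rational function $X$, and $X$ is real. Comparing the expansions at infinity, we get $X\sim u^{3/N}$, and so
\begin{equation}\label{integer}
3/N\in\Z .
\end{equation}
The sequences $t_j=vX(u+j)$ are trajectories of the model. The rational function $HX^{2N}$ is periodic, hence constant. So in the variables $(u,v)$ the area form is
\begin{equation}\label{flat}
\mathrm{const}\cdot v^{N-1}du\wedge dv .
\end{equation}

Now take $v=1$ and $u$ real. The inequalities $0<X(u)<X(u+1)<\infty$ hold near $+\infty$ and fail near $-\infty$. Let $u_*$ be the largest value at which they fail. At $u_*$ we have $0<t_1<t_2$, and either $t_0=0$ or $t_0=t_1$. The chord $t_1t_2$ of the convex arc $t>0$ has $a>0$ and $b<0$, so it is neither tangent nor isotropic. The same is then true of its reflection, the chord $t_0t_1$. Hence $t_0=0$. This chord has $b=0$, so $Q_0\ne b$.

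Near $u_*$ the intercept of the chord $t_0t_1$ is $b=t_0^\alpha(t_0^{\beta-\alpha}-a)$. If $\alpha\ge2$, then $da\wedge db$ vanishes at $u=u_*$, contrary to (\ref{flat}). So $\alpha=1$. This rules out $Q_0=a^2$, for which $N=2-\beta\le0$. For $Q_0=1$, (\ref{integer}) gives $\beta=2$. For $Q_0=a$, it gives $\beta=2$ or $\beta=5$.

In the last case, (\ref{law}) at the point $t_0$ reads $a_-a_+=(f')^2=25\,t_0^8$. As $u\to u_*$, the slope $a_+$ tends to $t_1^4>0$, so $a_-=O(t_0^8)$. But $t_{-1}$ is real, and therefore
$$
a_-=t_{-1}^4+t_{-1}^3t_0+t_{-1}^2t_0^2+t_{-1}t_0^3+t_0^4\ge c\,t_0^4,\qquad c>0 .
$$
This contradiction proves the lemma.
\end{proof}

\subsection{Counting the exceptional points}
Along the diagonal of $\tilde\gamma\times\tilde\gamma$, the leading term of $\omega^2$ is a constant multiple of
$$
(x_1-x_0)^2\,(f'')^4\,Q(\ell^*)^{-3}\,(dx_0\wedge dx_1)^2 .
$$
So $(f'')^4Q(\ell^*)^{-3}dx^6$ is a meromorphic differential of order six on $\tilde\gamma$, independent of the chart up to a constant factor. Its divisor has degree $-12$. At a non-exceptional point its order is $2N-6$, which is at most $0$ by Lemma \ref{branch}. At an exceptional point its order is at most $-6$. Hence there are at most two exceptional points.

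The real points of $\tilde\gamma\cong\C P^1$ form one circle, namely $\gamma$, and the tangents there are not isotropic. So the exceptional points, if there are any, form a complex conjugate pair. The Wronskian of the three binary forms of degree $d$ that parametrize the curve gives the Pl\"ucker formula
$$
\sum(\alpha+\beta-3)=3(d-2).
$$
If there are no exceptional points, then $d=2$.

Otherwise place them at $t=0$ and $t=\infty$. Both have orders $(\alpha,2\alpha)$, so the formula gives $d=2\alpha$. The tangent lines at these points then pull back to the polynomials $t^{2\alpha}$ and $1$. Take a line vanishing to order exactly $\alpha$ at $0$, and subtract a multiple of $t^{2\alpha}$ to make it vanish at $\infty$. Its order there is at least $\alpha$, so it is a multiple of $t^\alpha$. Thus the curve is $(1:t^\alpha:t^{2\alpha})$, a conic. This proves Theorem \ref{algebra}.

\begin{remark}
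The proof uses the analyticity of the table, and it needs an integral near a cycle or a foliation of the whole cylinder. It does not settle the version of Birkhoff's conjecture on the Sphere and the Hyperbolic plane in which only a thin neighborhood of the boundary is foliated by caustics.
\end{remark}

\end{document}
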